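# Power-law decay of critical connection probabilities in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, at the critical point, the probability of a connection to distance $n$ is at most $Cn^{-\alpha}$, in every dimension $d\ge2$. This holds for bond and site percolation on $\mathbb Z^d$, for the Poisson Boolean model with bounded radii, and for the Miller–Abrahams graph. Consequences include a Hölder bound on the percolation probability and a polynomial bound on the subcritical correlation length.

## 1. Introduction

Faggionato and Mimun [FM] proved that connection probabilities in Poisson random graphs with bounded edges decay exponentially below the critical density $\lambda_c$, and are at least $c(\lambda-\lambda_c)$ just above it. Their theorem gives no decay at $\lambda_c$, and does not control how the rate of decay vanishes there. Physics predicts power laws for both. To my knowledge, the best previous results are the following.

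- For $d=2$, power-law decay at criticality follows from Russo–Seymour–Welsh theory; see [G], and [ATT] for the Boolean model.
- On $\mathbb Z^d$ with $d\ge11$, the critical one-arm probability is of order $n^{-2}$ [KoNa, FH].
- On $\mathbb Z^d$ in the remaining dimensions, absence of percolation at $p_c$ was proved in 2026. Kozma and Nitzan [KN] had reduced it to a correlation inequality, which was proved in [L, CC, O]; see [BR, Go, J] for expositions. This argument gives no power law. As noted in [Is, §10.1], no polynomial bound was known even for the critical two-point function.
- In those dimensions, the best bound on the correlation length was $\exp(C|p-p_c|^{-2})$ [DKT].

### Models

Let $d\ge2$. Write $|\cdot|$ for the sup norm, $B_r(x)=x+[-r,r]^d$ and $B_r=B_r(0)$. Let $\Gamma$ be the symmetry group of the cube.

A *grain* is a compact connected subset of $\mathbb R^d\times\mathbb R$. The extra coordinate is needed only in Example 3, and we identify $\mathbb R^d$ with $\mathbb R^d\times\{0\}$. A set *meets* a region $U\subset\mathbb R^d$ if its projection to $\mathbb R^d$ intersects $U$. Diameters are those of projections.

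Consider a Poisson process of grains with intensity $\lambda\mathfrak m$. Its *clusters* are the components of the union of the grains, and $\lambda_c$ is the threshold for an unbounded cluster. We assume:

- **(G1)** $\mathfrak m$ is invariant under $\mathbb Z^d$ and $\Gamma$. Grains have diameter at most an integer $D$. The grains meeting a bounded region have finite measure.
- **(G2)** $0<\lambda_c<\infty$, and $0$ and $e_1$ lie in one cluster with positive probability.
- **(G3)** There is $C$ such that, for small $\varepsilon$ and every grain of diameter at least $\varepsilon$, the grains that intersect it and contain a point of $\mathbb Z^d$ have measure at least $\varepsilon^C$.

**Example 1: bond and site percolation.** The grains are the edges of $\mathbb Z^d$, or the $\ell^1$-balls of radius $1/2$ around its sites. Here $\mathfrak m$ is counting measure and $p=1-e^{-\lambda}$.

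**Example 2: the Boolean model.** The radius law is any $\nu\ne\delta_0$ of bounded support. Rescale so that $\nu[2\sqrt d,\infty)>0$. Constant radii give the Gilbert graph.

**Example 3: the Miller–Abrahams graph.** Poisson points $x,x'$ with independent marks $E,E'$ of law $\nu$ are joined when
$$\|x-x'\|_2+|E|+|E'|+|E-E'|\le\zeta .$$
Points with $|E|\ge\zeta/2$ are isolated. For the others, this rule says exactly that the grains
$$\{(y,t):\|y-x\|_2+|t-E|\le\zeta/2-|E|\}$$
intersect. Assume $\nu[-t,t]\ge t^C$ for small $t$, as holds for the physical laws $c|E|^{\gamma}dE$. Rescale so that $\zeta\ge10\sqrt d$. Then (G3) holds by taking $\|x-x'\|_2\le\varepsilon/2$ and $|E'|\le\varepsilon/4$.

### Results

Let $\pi_n(\lambda)$ be the probability that some cluster meets both $B_1$ and $\partial B_n$.

**Theorem 1.** *Under (G1)–(G3), there are $\alpha\in(0,1)$ and $C$ such that $\pi_n(\lambda_c)\le Cn^{-\alpha}$ for all $n\ge1$.*

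In Examples 2 and 3, a union bound gives the same estimate for the Palm probability $\mathbb P_{0,\lambda_c}(0\leftrightarrow S_n)$ of [FM].

**Corollary 2.**

1. *There is no unbounded cluster at $\lambda_c$, and $\lim_n\pi_n(\lambda)\le C(\lambda-\lambda_c)^{\alpha/(d+\alpha)}$ for $\lambda>\lambda_c$.*
2. *On $\mathbb Z^d$, $\mathbb P_{p_c}(0\leftrightarrow x)\le C|x|^{-2\alpha}$. The critical cluster of $0$ has at least $n$ sites with probability at most $Cn^{-\alpha/d}$.*
3. *For bond percolation, the Gilbert graph, and the Miller–Abrahams graph with a physical law, $\pi_n(\lambda)\le C\exp(-c(\lambda_c-\lambda)^{2/\alpha}n)$ for $\lambda<\lambda_c$.*

The exponent we obtain is very small. The random connection model with a general connection function is not covered.

### Idea of the proof

The Kozma–Nitzan inequality says that a cluster which hits a set of relay points does at least as well as the worst relay. Used directly at scale $R$, it loses a factor equal to the one-arm probability, because the relay must grow an arm from scratch. We remove this loss, assuming that the one-arm probability decays more slowly than a small power.

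We reveal a sparse family of boxes, which contain relays that already have long arms. A weak gluing estimate shows that a cluster crossing a layer has some chance of attaching such a relay. Over many layers this becomes likely, and we obtain a much better gluing estimate. A convolution argument turns it into a Harnack inequality, which allows the step to be repeated. After about $\log\log R$ steps the loss is bounded, and renormalisation produces an unbounded cluster.

## 2. Tools

Constants $c,C$ depend only on the model and are uniform over $\lambda\in[\lambda_c/2,\lambda_c]$. Sums over regions run over lattice points, and $\#$ counts lattice points. We use the Harris inequality and the Mecke equation for Poisson processes [LP].

For $x\in\mathbb Z^d$, let $\mathcal C_x$ be the cluster containing $x$, or $\{x\}$ if there is none. For $A\subset\mathbb Z^d$, write $x\leftrightarrow A$ if $\mathcal C_x$ contains a point of $A$. For a region $U$, write $x\rightsquigarrow U$ if $\mathcal C_x$ meets $U$.

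An *environment* consists of finitely many fixed grains and a Poisson process of intensity $\lambda\mathfrak m$ restricted to a bounded measurable set of grains. Conditioning on the grains that meet a region, or deleting the others, gives another environment. An environment is *fresh* on $U$ if no grain meeting $U$ is fixed or excluded.

A *target* is an increasing Borel function $F$ from compact sets to $[0,1]$. It is an *$r$-target* if it vanishes on sets of diameter less than $r$. Given an environment and a target, put
$$h(x)=\mathbb E F(\mathcal C_x).$$

By (G2) and Harris, we can fix an integer $\rho_0\ge20D$ such that, in any environment fresh on $B_{\rho_0}(x)$,
$$h(x)\ge c\,h(y)\quad\text{for every lattice neighbour $y$ of $x$.}\tag{1}$$

**Lemma 3 (Kozma–Nitzan inequality).** *For every environment, target, $o\in\mathbb Z^d$ and finite nonempty $A\subset\mathbb Z^d$,*
$$\mathbb E[F(\mathcal C_o);\,o\leftrightarrow A]\ge\mathbb P(o\leftrightarrow A)\min_A h.$$
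*In particular, if $h\ge t>0$ on $A$, then $\mathbb P(o\leftrightarrow A)\le h(o)/t$.*

*Proof.* This inequality is known for every increasing cluster function on a finite hypergraph with independent hyperedges. See [BR, Theorem 1 and §1.3] or [J, inequality (3) and §1].

Realise the Poisson part of the environment as a $1/n$-thinning of a process $\omega_n$ with $n$ times its intensity. Given $\omega_n$, each grain is an independent hyperedge. The vertices are the points of $A\cup\{o\}$, one vertex for each intersecting pair of grains, and one private vertex for each grain. So the inequality holds conditionally on $\omega_n$.

Two conditionally independent thinnings are within $O(1/n)$ of an independent pair in total variation. Hence the finitely many conditional expectations involved converge in $L^2$ to their means. ∎

The next lemma is needed only because grains may contain no lattice point.

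**Lemma 4.** *Let $O\subset\mathbb R^d\times\mathbb R$ be closed, and let $\mathcal C$ be its union with the clusters intersecting it. Suppose the environment is fresh on a finite set $A\subset\mathbb Z^d$. Let $\Delta$ be the $\mathfrak m$-measure of the grains that contain a point of $A$ and intersect $\mathcal C$. Then*
$$\mathbb P(\Delta\ge t)\le\big(1+(\lambda t)^{-1}\big)\,\mathbb P(\mathcal C\cap A\neq\emptyset).$$

*Proof.* By Mecke, $\lambda\mathbb E[\Delta;\mathcal C\cap A=\emptyset]$ is the expected number of grains that contain a point of $A$ and whose removal disconnects $O$ from $A$. There is at most one such grain, since a connecting chain can be stopped at its first grain containing a point of $A$. ∎

We use it with the following observation.

**(O)** Suppose a cluster meets $x$ and $\partial B_1(x)$, and at most $1/\varepsilon$ grains meet $B_1(x)$. Then one of its grains meeting $B_1(x)$ has diameter at least $\varepsilon$. By (G3), some lattice point within distance $2D+1$ of $x$ is an *anchor*: the grains that contain it and intersect the cluster have measure at least $c\varepsilon^C$. In a fresh region, more than $1/\varepsilon$ grains meet a given cube of radius $2$ with probability at most $Ce^{-1/\varepsilon}$.

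Next, let $S_i$ be finitely many events adapted to a filtration. Let $p_i$ be the conditional probability of $S_i$ given the previous step, and let $\tau$ be the first $i$ for which $S_i$ occurs. Then
$$\mathbb E\sum_{i\le\tau}p_i=\mathbb P(\tau<\infty),\qquad \mathbb E\min\Big(1,\sum_ip_i\Big)\le2\,\mathbb P(\tau<\infty).\tag{2}$$
The second relation follows from the first, because the minimum is at most $1_{\tau<\infty}+\sum_{i\le\tau}p_i$.

The following is a standard estimate of Shearer type.

**Lemma 5.** *Let $X_1,\dots,X_m$ be independent, and let $Y$ take at most $M$ values. Let $I$ be a random set of indices, independent of $(X,Y)$, with $\mathbb P(i\in I)\le1/n$ for all $i$. Let $Y'$ be a copy of $Y$ independent of everything else. For $0\le g\le1$,*
$$|\mathbb E g(Y,I,X_I)-\mathbb Eg(Y',I,X_I)|\le\sqrt{(\log M)/n}.$$

*Proof.* Write $\mathsf I$ for mutual information. By independence, $\mathsf I(Y;X_i\mid X_S)=\mathsf I(X_i;(Y,X_S))$, which increases with $S\not\ni i$. So for fixed $I$, the chain rule gives $\mathsf I(Y;X_I)\le\sum_{i\in I}\mathsf I(Y;X_i\mid X_{<i})$. The average over $I$ is at most $(\log M)/n$. Apply the inequalities of Pinsker and Jensen. ∎

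The last tool is proved by a reflection argument in the spirit of Ruzsa's triangle inequality.

**Lemma 6.** *Let $\mu$ be a $\Gamma$-invariant probability measure on $B_{12L}\cap\mathbb Z^d$ with atoms at most $ML^{-d}$, where $M\ge1$. Suppose that some random vector $Y$ has law at most $4|\Gamma|\mu$, and that $Y_1$ is uniform on an interval $J$ of $L$ integers. For $j\ge1$ and $k=4(1+(j+1)d)$,*
$$\mu^{*k}(x)\ge c_{j,d}\,M^{-2^{1-j}}L^{-d}\qquad\text{for all }x\in2\mathbb Z^d\text{ with }|x|\le L/(5d).$$

*Proof.* Here constants depend on $j$ and $d$. Take independent vectors $Y^{(1)},\dots,Y^{(d)}$, where $Y^{(i)}$ is distributed as $Y$ with coordinates $1$ and $i$ exchanged. Let $\sigma_i$ change the sign of coordinate $i$. Put
$$U=\sum_iY^{(i)},\qquad U'=\sum_i\sigma_iY^{(i)}.$$
Both laws are at most $C\mu^{*d}$, and $V=U-U'$ is uniform on $(2J)^d$.

*Flattening.* Let $X$ be independent of $(U,U')$, with law $\chi$ and atoms at most $M'L^{-d}$. The pair $(X+U,X+U')$ then has atoms at most $M'L^{-2d}$. Let $f,f'$ be its marginals and $\bar f=(f+f')/2$.

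The set $W=\{\bar f>2\sqrt{M'}L^{-d}\}$ has at most $L^d/(2\sqrt{M'})$ points. So both $X+U$ and $X+U'$ lie in $W$ with probability at most $1/4$, and $\bar f(W^c)\ge1/4$. Conditioning $\bar f$ on $W^c$ gives a probability measure that is at most $C\chi*\mu^{*d}$ and has atoms at most $8\sqrt{M'}L^{-d}$.

Starting from $\mu$ and repeating $j$ times, we obtain a law $\chi\le C\mu^{*(1+jd)}$ with $M'=64M^{2^{-j}}$.

*Lower bound.* Define $X,f,f'$ from this $\chi$. Then $f,f'\le C\mu^{*k/4}$, and each is supported on at most $(7kL)^d$ points. Put $t=(7k)^{-d}/40$. With probability at least $19/20$, both $f(X+U)$ and $f'(X+U')$ are at least $tL^{-d}$.

Let $\mathcal V$ be the set of $v$ for which this event has probability at least $1/2$ given $V=v$. Then $\#\mathcal V\ge0.9L^d$. Given $V=v$, the atoms of $X+U$ are at most $M'L^{-d}$. Hence, for $v\in\mathcal V$,
$$g(v):=\sum_yf(y)f'(y-v)\ge\frac{L^d}{2M'}\,t^2L^{-2d}.$$
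For $x$ as in the statement, $(2J)^d$ and $(2J)^d+x$ share at least $0.9L^d$ points. So $\#(\mathcal V\cap(\mathcal V+x))\ge0.7L^d$. By the symmetry of $\mu$,
$$C\mu^{*k}(x)\ge\sum_vg(v)g(v-x)\ge c(M')^{-2}L^{-d}.\qquad∎$$

## 3. The induction hypothesis

All spatial scales below are integers. In the original model, let $\theta_r=\mathbb P(0\rightsquigarrow\partial B_r)$. Let $\mathcal C^r$ be the cluster of $0$ formed by the grains meeting $B_r$. Define the median mass
$$m(r)=\max\{M:\ \mathbb P(0\rightsquigarrow\partial B_r,\ \#\mathcal C^r\ge M)\ge\theta_r/2\}.$$
For $r\ge\rho_0$ we have $1\le m(r)\le(5r)^d$. Given $\kappa>0$, set
$$\Phi(r)=\theta_r\big(r^{d+1}/m(r)\big)^\kappa.$$
Call $R$ a *record* if $\Phi(r)\le\Phi(R)$ for all $\rho_0\le r\le R$.

**Proposition 7.** *There are $\kappa>0$ and $R_0$ with the following property. If $\lambda\in[\lambda_c/2,\lambda_c]$ admits a record $R\ge R_0$, then an unbounded cluster exists with positive probability.*

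We prove this in Sections 3–7. Fix a record $R$ and write $\theta=\theta_R$. For $\rho_0\le r\le R$,
$$1\le\frac{\theta_r}{\theta}\le\Big(\Big(\frac Rr\Big)^{d+1}\frac{m(r)}{m(R)}\Big)^\kappa.\tag{3}$$

**Constants.** For an integer $j\ge1$, set
$$b=\frac1{100(d+1)},\quad k=4(1+(j+1)d),\quad K=240dk,\quad K'=50d^2K,\quad a=\frac b{K'+2}.$$
Since $1/a$ grows linearly in $j$, we can fix $j$ such that $6d\,2^{-j}\le ab/4$. Assume $\kappa\le ab/(32(d+1)k)$. Below, "large" always refers to a threshold independent of $\kappa$, which is chosen last.

**Shells.** A *shell of thickness $r$* is a set $\{s\le\varphi\le s+r\}$ of diameter at most $10R$, with $s\in\mathbb Z$, of one of two kinds:

- $\varphi(x)=|x-u|$, with $u\in\mathbb Z^d$ and $s\ge0$;
- $\varphi(x)=-\operatorname{dist}(x,Q)$, with $Q$ a lattice rectangle and $s+r\le0$.

In both cases $\varphi$ is 1-Lipschitz. From any lattice point of the shell, one can raise $\varphi$ by an integer $t$, up to level $s+r$, by moving a distance $t$ to another lattice point.

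A *source* is a lattice point $o$ with $\varphi(o)\le s$. For $t\ge s$, put $E_t=\{o\rightsquigarrow\{\varphi\ge t\}\}$. This event depends only on the grains meeting $\{\varphi\le t\}$.

We consider two properties of a scale $r$ and a parameter $N$.

**(S)** For every shell of thickness $r$, source $o$, and environment fresh on the shell, there is a measure $w$ on the lattice points of the shell, of mass $\mathbb P(E_{s+r})$, such that every $r$-target satisfies
$$h(o)\ge N^{-a}\Big(\frac{w(h)}\theta-\frac{\mathbb P(E_s)}N\Big).$$
Here $w(h)=\sum_y w(y)h(y)$. The measure $w$ depends on the environment measurably, and only through the law of the grains meeting $\{\varphi\le s+r\}$.

**(H)** For every $x\in\mathbb Z^d$, environment fresh on $B_{Kr}(x)$, and $r$-target,
$$h(x)\ge N^{-a}r^{-d}\sum_{y\in B_{3r}(x)}h(y)-\frac\theta N.$$

Call $(N,\rho)$ a *good pair* if $\rho\ge\rho_0$, $R/N^3\le\rho\le R/N^2$, properties (S) and (H) hold at scale $\rho$, and
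$$\theta_\rho\le N^{4(d+1)\kappa}\theta,\tag{4}$$
$$\mathbb P\big(0\rightsquigarrow\partial B_\rho,\ \#\mathcal C^{5K\rho}>N^{1/4}m(\rho)\big)\le N^{-4b}\theta.\tag{5}$$

**Lemma 8.** *If $R$ is large, then $(R^{1/3},\rho_0)$ is a good pair.*

*Proof.* Put $N=R^{1/3}$. Inequality (4) follows from (3), and gives $\theta\ge cN^{-a/2}$. The event in (5) is empty. Property (H) follows from (1).

For (S), take $\varepsilon=(\log R)^{-2}$ and use only the grains meeting $\{\varphi\le s+\rho_0\}$. On $E_{s+\rho_0}$, apply (O) at a point where the cluster of $o$ meets the middle level of the shell. Choose an anchor $Y$ in the shell by a fixed rule.

This fails only if more than $1/\varepsilon$ grains meet some lattice cube of radius $2$ centred within distance $1$ of that level. That event is independent of $E_s$ and has probability at most $CR^de^{-1/\varepsilon}\le t_0:=\theta/(2N)$. On it, let $Y$ be a fixed lattice point of the shell.

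Let $w$ be the law of $Y$ restricted to $E_{s+\rho_0}$. Lemmas 4 and 3 give
$$w\{h\ge t\}\le(\log R)^Ch(o)/t+t_0\mathbb P(E_s).$$
Integrate over $t\in[t_0,1]$, and bound the integral over $[0,t_0]$ by $t_0\mathbb P(E_s)$. We get
$$w(h)\le(\log R)^Ch(o)+\theta\,\mathbb P(E_s)/N.$$
Since $\theta\ge cN^{-a/2}$, this implies (S). ∎

## 4. Attaching a relay in one layer

Fix a good pair $(N,\rho)$ with $N$ large. Put
$$q=N^{-a},\qquad \ell=100K\rho,\qquad G=\theta_\rho/\theta.$$
By (4), $1\le G^k\le N^{ab/8}$.

Consider a shell of thickness $r\ge\ell$, a source $o$, and an environment fresh on the shell. Put $s_i=s+i\ell$. When $s_i\le s+r$, *layer $i$* is $\{s_{i-1}\le\varphi\le s_i\}$. Let $\mathcal F_i$ be generated by the grains meeting $\{\varphi\le s_i\}$.

The *centres* of layer $i$ form a fixed maximal set of lattice points of $\{\varphi=s_i-\ell/2\}$ at mutual distances at least $10K\rho$. Let $X_i$ be the configuration of grains meeting the cubes $B_{2\rho}(z)$ around these centres. It is independent of $\mathcal F_{i-1}$.

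A *relay rule* assigns to each centre $z$ a set $A_z\subset B_\rho(z)\cap\mathbb Z^d$, determined by $\mathcal F_{i-1}$ and $X_i$, such that
$$\mathbb P(v\rightsquigarrow\partial B_{4K\rho}(z)\mid X_i)\ge N^{-b}\qquad\text{for all }v\in A_z.\tag{6}$$
Let $S_i$ be the event that $o\leftrightarrow\bigcup_zA_z$ using only grains meeting $\{\varphi\le s_i\}$. Define the normalised density of relays
$$g_i(z)=\frac{\mathbb E[\#A_z\mid\mathcal F_{i-1}]}{\theta\,\#B_\rho}.$$
Every relay $v$ satisfies $v\rightsquigarrow\partial B_\rho(v)$, so $g_i\le G$.

**Lemma 9.** *There is an $\mathcal F_{i-1}$-measurable measure $w_i$ on the centres, of mass between $\mathbb P(E_{s_i}\mid\mathcal F_{i-1})$ and $1_{E_s}$, such that every relay rule satisfies*
$$\mathbb P(S_i\mid\mathcal F_{i-1})\ge N^{-1/2}\big(w_i(g_i)-N^{-b}1_{E_s}\big).$$
*For a given shell and source, $w_i$ is a function only of the grains meeting $\{\varphi\le s_{i-1}\}$.*

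*Proof.* **Step 1: the source.** Condition on $\mathcal F_{i-1}$ and $X_i$, and delete the grains not meeting $\{\varphi\le s_i\}$. In this environment, let $h$ correspond to the $\rho$-target "contains a point of $\bigcup_z A_z$ and has diameter at least $\rho$".

Apply (S) to the shell of thickness $\rho$ starting at level $s_{i-1}+40K\rho$. This gives
$$\mathbb P(S_i\mid\mathcal F_{i-1},X_i)\ge q\big(w(h)/\theta-1_{E_s}/N\big).\tag{7}$$
The cubes $B_{2\rho}(z)$ lie beyond this shell, so $w$ does not depend on $X_i$.

Each $y$ in the support of $w$ is at distance at least $9K\rho$ from every centre, and within $20K\rho$ of some centre $z(y)$. Let $w_i$ be the image of $w$ under $y\mapsto z(y)$.

**Step 2: a Harnack chain.** Fix such a $y$. Put $z=z(y)$ and $T_z=\{x:2K\rho\le|x-z|\le4K\rho\}$. We claim that
$$h(y)\ge\frac{q^{K'}}{(9K\rho)^{d}}\sum_{x\in T_z}h(x)-\frac{K'\theta}N.\tag{8}$$

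Given a lattice point $x\in T_z$, take a monotone lattice path from $y$ to $x$. Its length is at most $24dK\rho$, so it meets at most $4d+1$ of the cubes of radius $2K\rho$ around centres. Replace each passage through such a cube by a path on its surface of length at most $8dK\rho$. This uses $d\ge2$.

Along the new path choose $x_0=y,x_1,\dots,x_{K'}=x$ with $|x_t-x_{t+1}|\le\rho$. The cubes $B_{(K+1)\rho}(x_t)$ lie within $30K\rho$ of $y$, and at distance more than $D$ from the revealed cubes. So the environment is fresh on them, and (H) gives
$$\min_{B_\rho(x_t)}h\ge q\rho^{-d}\sum_{B_\rho(x_{t+1})}h-\theta/N.$$
Iterating gives $h(y)\ge q^{K'}\rho^{-d}\sum_{B_\rho(x)}h-K'\theta/N$. Since $T_z$ is covered by $(9K)^d$ cubes $B_\rho(x)$ with $x\in T_z$, (8) follows.

**Step 3: mass transport.** For a lattice point $v\in B_\rho(z)$, let $\mathcal K_v$ be its cluster formed by the grains meeting $B_{4K\rho}(z)$.

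For $v\in A_z$, apply (S) to these grains, conditioned on $X_i$. Use the source $v$, the shell $\{3K\rho\le|x-z|\le3K\rho+\rho\}$, and the target "has at least $m(\rho)$ lattice points in $T_z$ and diameter at least $\rho$". Each point of this shell achieves the target with probability at least $\theta_\rho/2\ge\theta/2$. By (6),
$$\mathbb P\big(\#(\mathcal K_v\cap T_z)\ge m(\rho)\mid\mathcal F_{i-1},X_i\big)\ge q\big(\tfrac12N^{-b}-N^{-1}\big)\ge\tfrac14qN^{-b}.$$

For every configuration, counting cluster by cluster gives
$$\#\Big(T_z\cap\bigcup_{v\in A_z}\mathcal K_v\Big)\ge\sum_{v\in A_z}\frac{\#(\mathcal K_v\cap T_z)}{\#\mathcal K_v}.$$
If a numerator is at least $m(\rho)$, the ratio is at least $N^{-1/4}$ unless the event in (5) occurs at $v$. Therefore
$$\mathbb E\Big[\sum_{T_z}h\,\Big|\,\mathcal F_{i-1}\Big]\ge N^{-1/4}\,\theta\,\#B_\rho\,\big(\tfrac14qN^{-b}g_i(z)-N^{-4b}\big)^+.\tag{9}$$

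Average (7) and (8) over $X_i$ and insert (9). Since $q^{K'+2}=N^{-b}$ and $4N^{a-3b}\le\frac12N^{-b}$, we obtain
$$\mathbb P(S_i\mid\mathcal F_{i-1})\ge cN^{-1/4-2b}\,w_i\big((g_i-\tfrac12N^{-b})^+\big)-\frac{K'+1}N1_{E_s}.$$
For large $N$ this implies the lemma. ∎

## 5. Many layers

The next estimate no longer contains the loss $q$.

**Lemma 10.** *In the setting of Section 4, suppose $r\ge N^{3/2}\rho$, and put $n=\lfloor\sqrt{r/\ell}\rfloor$. For $i\le n^2$ there are measures $\nu_i$ on the centres of layer $i$, each of mass $\mathbb P(E_{s+r})$, such that*
$$w=n^{-2}\sum_i\nu_i*\mathrm{Unif}(B_\rho\cap\mathbb Z^d)$$
*satisfies, for every $\ell$-target,*
$$4G(\log N)^2\,h(o)\ge\frac{w(h)}\theta-3GN^{-b}\,\mathbb P(E_s).$$
*The measures $\nu_i$ depend on the environment only as allowed in (S).*

*Proof.* We have $n\ge N^{1/2}$ and $r/2\le n^2\ell\le r$. Let $\nu_i$ be $\mathbb Ew_i$ scaled down to mass $\mathbb P(E_{s+r})$.

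Split the $n^2$ layers into $n$ groups of $n$. Choose one layer uniformly from each group, independently of each other and of the grains. Let $I$ be the chosen set, and $I_i=I\cap[1,i-1]$.

Given $I$, for $i\in I$ and $v$ within distance $\rho$ of a centre of layer $i$, define
$$Z_v=\mathbb E[F(\mathcal C_v)\mid X_{I_i},X_i],\qquad Z_v^*=\mathbb E[F(\mathcal C_v)\mid X_I].$$
Fix $t\in[N^{-b},1]$ and set $A_z=\{v\in B_\rho(z):Z_v\ge t\}$. This is a relay rule, because $F(\mathcal C_v)>0$ forces $v\rightsquigarrow\partial B_{4K\rho}(z)$, and this event and $X_i$ are jointly independent of $X_{I_i}$. The density $g_i(z)$ is a function of $(I_i,X_{I_i})$.

Let $S=\bigcup_{i\in I}S_i$. We bound $\mathbb P(S)$ from both sides.

**Upper bound.** On $S$, take the first successful layer $i$. By a fixed rule, choose a relay $v$ that witnesses $S_i$. Given $I$, this choice is $\mathcal F_i$-measurable, and the later $X$'s are independent of $\mathcal F_i$. Hence
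$$\mathbb E[Z_v^*;S]=\mathbb E[Z_v;S]\ge t\,\mathbb P(S).$$
Lemma 3, applied conditionally on $(I,X_I)$, gives $\mathbb P(S,\,Z_v^*\ge u)\le h(o)/u$. Integrating over $u$,
$$t\,\mathbb P(S)\le\tfrac t2\mathbb P(S)+h(o)\log(2/t).$$
Thus
$$\mathbb P(S)\le2(\log N)\,h(o)/t.\tag{10}$$

**Lower bound.** Put $\xi_i=w_i(g_i)-N^{-b}1_{E_s}\le G$. The quantity $(nG)^{-1}\sum_{i\in I}\xi_i^+$ is at most $1$. By Lemma 9 and $n\ge N^{1/2}$, it is also at most $\sum_{i\in I}\mathbb P(S_i\mid\mathcal F_{i-1},I)$. So (2) gives
$$2G\,\mathbb P(S)\ge n^{-2}\sum_{i\le n^2}\mathbb E[\xi_i\mid i\in I].\tag{11}$$

It remains to decouple $w_i$ from $g_i$. Sample $Y$ to equal the centre $z$ with conditional probability $w_i(z)$, and to equal a symbol $*$ otherwise. Put $g_i(*)=0$. The shell has diameter at most $10R$, so $Y$ takes at most $N^{4d}$ values.

Condition on $\mathcal F_0$ and on $i\in I$. The $X$'s remain independent with the same laws. The set $I_i$ is independent of $(X,Y)$ and contains each index with probability at most $1/n$. Apply Lemma 5 on $E_s$, noting that $w_i=0$ off $E_s$. With $\bar g_i=\mathbb E[g_i\mid i\in I]$, we get
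$$\mathbb E[w_i(g_i)\mid i\in I]\ge\nu_i(\bar g_i)-G\sqrt{4d(\log N)/n}\;\mathbb P(E_s).$$
The square root is at most $N^{-b}$. Combining this with (10) and (11),
$$\frac{4G(\log N)\,h(o)}t\ge n^{-2}\sum_i\nu_i(\bar g_i)-2GN^{-b}\,\mathbb P(E_s).$$

Finally, integrate over $t\in[N^{-b},1]$. We have $\mathbb EZ_v=h(v)$ and $\mathbb P(Z_v>0)\le\theta_\rho$, so
$$\int_{N^{-b}}^1\bar g_i(z)\,dt\ge\frac1{\theta\,\#B_\rho}\sum_{v\in B_\rho(z)}h(v)-GN^{-b}.$$
The lemma follows. ∎

## 6. The induction step

**Lemma 11.** *If $(N,\rho)$ is good and $N$ is large, then there is a good pair $(N',\rho')$ with $N'=N^{b/2}$.*

*Proof.* Let $r\in[R/N'^3,R/N'^2]$. Then $r\ge N^{3/2}\rho$ and $\theta_r\le G\theta\le N'^a\theta$. We first prove (S) and (H) with parameter $N'$ at every such scale. We then choose a scale at which (4) and (5) also hold.

**Step 1: (S).** This follows from Lemma 10, since $4G(\log N)^2\le N'^a$ and $3GN^{-b}\le1/N'$.

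**Step 2: (H).** Put $L=20dr$, so that $12L\le R$. In an environment fresh on $B_{12L}$, apply Lemma 10 with $\varphi(x)=|x|$, source $0$, thickness $4L$, and each $s\in\{4L,\dots,4L+\ell-1\}$. Here $\mathbb P(E_{s+4L})\ge\theta$ and $\mathbb P(E_s)\le G\theta$.

Normalise the resulting measures, and average over $s$ and over $\Gamma$. This gives a $\Gamma$-invariant probability measure $\mu$ on $B_{12L}$ that depends on neither the environment nor the target. By symmetry and translation invariance,
$$h(x)\ge\frac1{4G(\log N)^2}\sum_y\mu(y)h(x+y)-3G^2N^{-b}\theta\tag{12}$$
for every $r$-target and every environment fresh on $B_{12L}(x)$.

We check the hypotheses of Lemma 6. The atoms of $\mu$ are at most $\rho^{-d}\le N^{3d}L^{-d}$. Before symmetrisation, $\mu$ is the law of $z+\xi$, where $\xi$ is independent of $z$ and uniform on $B_\rho\cap\mathbb Z^d$. The norm $|z|$ is uniform on an interval containing between $2L$ and $4L$ integers.

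Move $z$ by a symmetry so that $z_1=|z|$. The first coordinate of $z+\xi$ then has constant mass on some interval $J$ of $L$ integers, and $J$ has probability at least $1/4$. Conditioning on this coordinate lying in $J$ gives the vector $Y$ required in Lemma 6.

Now suppose the environment is fresh on $B_{Kr}(x)=B_{12Lk}(x)$. Iterate (12) $k$ times and apply Lemma 6 with $M=N^{3d}$. By the choice of $j$,
$$h(x)\ge\frac{cN^{-ab/4}}{G^k(\log N)^{2k}}\,r^{-d}\sum_{y\in2\mathbb Z^d\cap B_{4r}}h(x+y)-3kG^2N^{-b}\theta.$$
By (1), the sum is at least $c\sum_{B_{3r}(x)}h$. Since $G^k\le N^{ab/8}$ and $N'^{-a}=N^{-ab/2}$, this proves (H).

**Step 3: growth of the median mass.** We claim that
$$\mathbb P(0\rightsquigarrow\partial B_r,\ \#\mathcal C^{5Kr}\ge M)\ge N'^{-4b}\theta\ \Longrightarrow\ m(u)\ge M\text{ for }N'^{6b}r\le u\le R.\tag{13}$$

Take $\varphi(x)=|x|$ and $o=0$. Put $u_i=r+20Kri$ for $0\le i\le n:=\lfloor(u-r)/(20Kr)\rfloor$. Let $\mathcal G_i$ be generated by the grains meeting $B_{u_i}$, and let $S_i'=E_r\cap\{\#\mathcal C^{u_i}\ge M\}$.

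Condition on $\mathcal G_{i-1}$ and keep only the grains meeting $B_{u_i}$. Apply (S) to the shell of thickness $r$ starting at $u_{i-1}+10Kr$, with the target "has at least $M$ lattice points and diameter at least $r$". For every $x$ in this shell the environment is fresh on $B_{5Kr}(x)$. Hence
$$\mathbb P(S_i'\mid\mathcal G_{i-1})\ge N'^{-a}\big(N'^{-4b}\mathbb P(E_{u_i}\mid\mathcal G_{i-1})-1_{E_r}/N'\big).$$
Take expectations on the complement of $S_{i-1}'$ and sum over $i$. The events $S_i'$ increase with $i$ and lie in $E_r$, so
$$\theta_r\ge nN'^{-a}\big(N'^{-4b}\,\mathbb P(E_u,\#\mathcal C^u<M)-\theta_r/N'\big).$$
We have $n\ge N'^{6b}/(40K)$, $\theta_r\le N'^a\theta$ and $a<b$. For large $N'$ it follows that $\mathbb P(E_u,\#\mathcal C^u<M)\le\theta/2\le\theta_u/2$. This proves (13).

**Step 4: choice of $\rho'$.** Taking $M=m(r)$ and $u=R$ in (13) gives $m(r)\le m(R)$. So (3) yields (4), with parameter $N'$, at every scale $r$ in our range.

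Consider the scales
$$r_i=\lceil R/N'^3\rceil\,\lceil N'^{6b}\rceil^i,\qquad 0\le i\le i_0:=12(d+1).$$
They all lie in the range, because $6bi_0<1$. By (3),
$$m(r_{i_0})\le m(R)\le N'^{3(d+1)}m(r_0).$$
Hence $m(r_{i+1})\le N'^{1/4}m(r_i)$ for some $i<i_0$. Set $\rho'=r_i$. If (5) failed for $(N',\rho')$, then (13) would give $m(r_{i+1})>N'^{1/4}m(r_i)$, a contradiction. ∎

## 7. Proof of Proposition 7

Let $\mathbb L=\{0\}\cup\{\mathbf i\in\mathbb Z^2:i_1\ge1\}$, viewed inside $\mathbb Z^d$. Fix $\eta>0$ such that $1-2\eta$ exceeds the site percolation threshold of $\mathbb L$. Put
$$\delta=\eta^2/(120d),\qquad R_1=\lfloor R/10\rfloor.$$

Let $N_0$ be a large constant, and suppose $R\ge R_0:=N_0^3$. By Lemma 8 and repeated use of Lemma 11, there is a good pair $(N,\rho)$ with $N_0\le N\le N_0^{2/b}$. Put $\xi=N^{4(d+1)\kappa}-1$. Once $N_0$ is fixed, we can make $\xi$ as small as we wish by choosing $\kappa$ small.

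Let $\mathcal S$ be the event that, given the grains meeting $B_\rho$, the conditional probability of $0\rightsquigarrow\partial B_R$ is at least $1-2\xi$. By (4), $\theta_\rho-\theta\le\xi\theta$. Markov's inequality therefore gives
$$\mathbb P(\mathcal S)\ge\theta/2.\tag{14}$$

**Lemma 12.** *For $N_0$ large and then $\kappa$ small, the following holds. Let $u,u'\in\mathbb Z^d$ with $|u-u'|\le R_1/2$. If the environment is fresh on $B_{4R_1}(u)$ and $o\notin B_{4R_1}(u)$, then*
$$\mathbb P\big(o\rightsquigarrow B_{2R_1}(u),\ o\not\rightsquigarrow B_{2R_1}(u')\big)\le d\delta.$$

*Proof.* The coordinate hyperplanes through $v$ cut the faces of $B_{R_1}(v)$ into $f=d2^d$ closed pieces, which the symmetries permute transitively. Say that $v$ *hits* a piece if it reaches it using grains meeting $B_{R_1}(v)$. Put $\xi'=(2\xi)^{1/f}$.

On $\mathcal S$, Harris's inequality shows that $0$ hits some particular piece with conditional probability at least $1-\xi'$. This is the usual square-root trick. By (14) and symmetry, each fixed piece has this property with probability at least $\theta/(2f)$.

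Let $r=\lfloor R_1/(2d)\rfloor$. For $0\le t\le d$, let $Q_t$ be the rectangle centred at $u$ with half-sides $R_1+tr$ in the first $t$ coordinates and $2R_1+tr$ in the others. Then $Q_0=B_{2R_1}(u)$ and $Q_d\subset B_{2R_1}(u')$. So it suffices to show
$$\mathbb P(o\rightsquigarrow Q_{t-1},\ o\not\rightsquigarrow Q_t)\le\delta.$$

Each lattice point $v$ within distance $r$ of $Q_{t-1}$ has a piece contained in $Q_t$: take the piece normal to $e_t$ that points towards $u$ in every coordinate.

Use the shell $\{-r\le\varphi\le0\}$ with $\varphi=-\operatorname{dist}(\cdot,Q_{t-1})$. Since $\rho\le R/N^2$, it contains $n=\lceil N\rceil$ layers. In layer $i$, declare $v\in B_\rho(z)$ a relay if, given $X_i$, it hits its piece with probability at least $1-2\xi'$. This rule satisfies (6).

The configuration $X_i$ includes the grains meeting $B_\rho(v)$. So the first paragraph and Markov's inequality show that $v$ is a relay with probability at least $\theta/(4f)$. The rule depends only on $X_i$, hence $g_i\ge1/(4f)$.

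Let $S=\bigcup_{i\le n}S_i$. Lemma 9 and the identity in (2) give
$$1\ge nN^{-1/2}\Big(\frac{\mathbb P(o\rightsquigarrow Q_{t-1},\,S^c)}{4f}-N^{-b}\Big).$$
Lemma 3, applied conditionally on $X_i$ with the target "meets $Q_t$", gives $\mathbb P(S_i,\,o\not\rightsquigarrow Q_t)\le2\xi'$. The probability to be bounded is therefore at most
$$4f(N^{-1/2}+N^{-b})+2\lceil N\rceil\xi'.$$
Choose $N_0$ so that the first term is at most $\delta/2$. Then choose $\kappa$ so that the second is at most $\delta/2$ for all $N\le N_0^{2/b}$. ∎

We finish with a dynamic renormalisation in the manner of [GM, KN].

Cover $\partial B_R$ by a bounded number of cubes $B_{2R_1}(u)$ with $u\in\partial B_R\cap\mathbb Z^d$. Apply the square-root trick on $\mathcal S$, with $\kappa$ small. For some such $u$, with positive probability, the grains meeting $B_\rho$ have the following property: given them, $0$ reaches $B_{2R_1}(u)$ through grains meeting $B_R$ with probability greater than $1-\eta$. By symmetry we may assume $u_1=R$.

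For $\mathbf i\in\mathbb L$, define
$$\text{block }\mathbf i=u+10R_1\mathbf i+[-5R_1,5R_1)^d,\qquad\text{core }\mathbf i=B_{2R_1}(u+10R_1\mathbf i).$$
A grain *belongs* to the block, if any, that contains the lexicographically first point of its projection. To *explore* a site is to reveal the grains belonging to its block.

Initially, reveal the grains that meet $B_R$ and do not belong to block $0$. These belong to no block, and they include all grains meeting $B_\rho$.

Call an unexplored site $\mathbf i$ *promising* if, with conditional probability at least $1-\eta$, the origin reaches its core using the revealed grains and the grains belonging to $\mathbf i$. A promising site remains promising when other sites are explored. By the choice of $u$, site $0$ is promising with positive probability.

Explore a promising site $\mathbf i$. Declare it *good* if the origin reaches its core through revealed grains, and all its unexplored neighbours are now promising.

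Let $\mathbf j$ be such a neighbour. Consider the environment made of the previously revealed grains and the random grains belonging to $\mathbf i$ or $\mathbf j$. Apply Lemma 12 at most $30$ times along the segment joining the two block centres. The probability that the origin reaches core $\mathbf i$ but not core $\mathbf j$ is at most $30d\delta=\eta^2/4$.

By Markov's inequality, the probability that core $\mathbf i$ is reached but $\mathbf j$ does not become promising is at most $\eta/4$. So, given the past, $\mathbf i$ is good with probability at least $1-2\eta$.

Start at site $0$ and keep exploring unexplored neighbours of good sites. By the standard comparison with site percolation [G, Lemma 7.24], infinitely many sites are good with positive probability. On that event $\mathcal C_0$ is unbounded. ∎

## 8. Proofs of the main results

*Proof of Theorem 1.* Let $\lambda\in[\lambda_c/2,\lambda_c)$ and $n\ge\rho_0$. A maximiser of $\Phi$ on $[\rho_0,n]$ is a record. By Proposition 7 it is smaller than $R_0$. Therefore
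$$\theta_n\,(n/5^d)^\kappa\le\Phi(n)\le R_0^{(d+1)\kappa}.$$
Since $\theta_n$ is continuous in $\lambda$, we get $\theta_n(\lambda_c)\le Cn^{-\kappa}$. For Example 1, a union bound completes the proof.

In general, use (O) with $\varepsilon=(\log n)^{-2}$, and Lemma 4 with $O=\partial B_n\times\mathbb R$ and $A=B_{2D+2}\cap\mathbb Z^d$. For large $n$ they give
$$\pi_n\le(\log n)^C\theta_{n-2D-2}+Ce^{-(\log n)^2}.$$
Take $\alpha=\kappa/2$. ∎

*Proof of Corollary 2.*

1. The monotone coupling gives $\pi_n(\lambda)\le\pi_n(\lambda_c)+Cn^d(\lambda-\lambda_c)$. Choose $n$ of order $(\lambda-\lambda_c)^{-1/(d+\alpha)}$.

2. The event $0\leftrightarrow x$ requires two arms of length of order $|x|$ in disjoint boxes. A cluster with $n$ sites has diameter at least $n^{1/d}-1$.

3. Let $u_n$ be the one-arm probability for bond percolation, and $\lambda\mathbb P_{0,\lambda}(0\leftrightarrow S_n)$ for the Poisson graphs. By [DRT] and [FM, §3.3] respectively,
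$$u_n\le\frac Cn\Big(\sum_{i<n}u_i\Big)\frac{du_n}{d\lambda}\qquad\text{on }[\lambda_c/2,\lambda_c].$$
Theorem 1 bounds the sum by $Cn^{1-\alpha}$. Integrating up to $\lambda_c$ gives $u_n(\lambda)\le C\exp(-c(\lambda_c-\lambda)n^\alpha)$.

   Take $n_0=\lceil C(\lambda_c-\lambda)^{-2/\alpha}\rceil$. By a union bound, a cluster crosses from $B_{n_0}$ to $\partial B_{3n_0}$ with probability at most $Cn_0^d\exp(-cn_0^{\alpha/2})$. This is below any prescribed constant if the constant in $n_0$ is large. The translates of this event by $n_0\mathbb Z^d$ have bounded range of dependence. Counting paths of blocks gives $\pi_n\le Ce^{-cn/n_0}$. The case $\lambda<\lambda_c/2$ follows by monotonicity. ∎

## References

- [ATT] D. Ahlberg, V. Tassion, A. Teixeira, *Sharpness of the phase transition for continuum percolation in $\mathbb R^2$*, arXiv:1605.05926.
- [BR] A. Blanc-Renaudie, *Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$*, arXiv:2610.10502.
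- [CC] *Kozma–Nitzan connection inequalities for Bernoulli percolation*, AI-generated manuscript prompted by A. Bou-Rabee, 2026.
- [DKT] H. Duminil-Copin, G. Kozma, V. Tassion, *Upper bounds on the percolation correlation length*, arXiv:1902.03207.
- [DRT] H. Duminil-Copin, A. Raoufi, V. Tassion, *Sharp phase transition for the random-cluster and Potts models via decision trees*, Ann. of Math. 189 (2019).
- [FH] R. Fitzner, R. van der Hofstad, *Mean-field behavior for nearest-neighbor percolation in $d>10$*, Electron. J. Probab. 22 (2017).
- [FM] A. Faggionato, H. A. Mimun, *Connection probabilities in Poisson random graphs with uniformly bounded edges*, ALEA 16 (2019), 463–486.
- [G] G. Grimmett, *Percolation*, 2nd ed., Springer, 1999.
- [GM] G. Grimmett, J. Marstrand, *The supercritical phase of percolation is well behaved*, Proc. Roy. Soc. London A 430 (1990).
- [Go] J.-B. Gouéré, *On the proof of the Kozma–Nitzan conjecture*, arXiv:2610.30063.
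- [Is] *Polynomial one-arm decay for the critical Ising model in dimension three*, arXiv:2612.12311.
- [J] J. Jorritsma, *Exploration-based proof of the Kozma–Nitzan inequality*, arXiv:2612.12949.
- [KN] G. Kozma, S. Nitzan, *A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality*, arXiv:2401.12397.
- [KoNa] G. Kozma, A. Nachmias, *Arm exponents in high dimensional percolation*, J. Amer. Math. Soc. 24 (2011).
- [L] J. Leder, *$\theta(p_c)=0$ for Bernoulli bond percolation on $\mathbb Z^d$ in all dimensions $d\ge2$, in Lean 4/Mathlib*, Anthropic, 2026.
- [LP] G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.
- [O] OpenAI, *Critical bond and site percolation on the cubic lattice*, preprint, 2026.
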